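\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pH}{{}^{p}H}

\title[Branching laws for all irreducible representations]{Branching laws for all irreducible representations of $p$-adic classical and metaplectic groups}
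\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Bessel and Fourier--Jacobi multiplicities, and their Ext analogues, for all irreducible representations of $p$-adic orthogonal, unitary, symplectic and metaplectic groups. The answer is given by one complex of sheaves, built from a family of quadratic forms on the variety of Langlands parameters. We also describe the Hecke module that governs the problem by explicit polynomial generators.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb{Q}_p$. D.~Prasad \cite{Pr92} determined the restriction of representations of $\GL_2$ over a quadratic extension to $\GL_2(F)$ and to its inner form. S.~P.~Patel \cite{Patel} took up the same question for the metaplectic cover. A main tool in both papers is a short exact sequence in which an open orbit gives the submodule and a closed orbit gives the quotient. Parts (A) and (B) of the main theorem of \cite{Patel} set aside the representations for which the quotient contributes. We consider the analogous sequences for the Gan--Gross--Prasad pairs of any rank, and show that, when the quotient is kept and the representations vary in families, they determine the whole branching law.

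Let $E$ be $F$ or a quadratic extension of $F$. Let $G,G'$ be the full isometry groups of two non-degenerate spaces $W,W'$ over $E$, of one of the following kinds \cite{GGP1}.
\begin{enumerate}
\item \emph{Bessel case.} The spaces are both quadratic or both hermitian, and one is the sum of the other, a line and some hyperbolic planes.
\item \emph{Fourier--Jacobi case.} The spaces are both symplectic or both skew-hermitian, and differ by hyperbolic planes. In the symplectic case $G$ is replaced by its metaplectic cover, and its representations are taken to be genuine.
\end{enumerate}
For smooth representations $\pi,\pi'$ of $G,G'$, let $\cC(\pi,\pi')$ be the space of twisted coinvariants of $\pi\boxtimes\pi'$ under the Bessel or Fourier--Jacobi subgroup. Let $m_i(\pi,\pi')$ be the dimension of the $i$-th derived functor of $\cC$, and put $m=m_0$. Thus $m_i$ is the dimension of
\[
\Ext^i_{G'}(\pi,\pi'^\vee)\qquad\text{or}\qquad \Ext^i_{G'}(\pi\otimes\bar\omega,\pi'^\vee)
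\]
when $\dim W=\dim W'+1$ or $W=W'$ respectively, where $\omega$ is the Weil representation. We recall what is known.

\begin{theorem}[\cite{AGRS,Sun,GGP1,Wa,BP,GI,At}]\label{tempered}
For irreducible $\pi,\pi'$ one has $m(\pi,\pi')\le1$. For tempered $\pi,\pi'$, equality is decided by the root number rule of Gan, Gross and Prasad.
\end{theorem}

This rule extends to generic $L$-packets \cite{MW,GI}. For $L$-packets of Arthur type there is a conjecture in terms of \emph{relevant} pairs of Arthur parameters \cite{GGP2}. Chen, Chong and Wang \cite{CCW} study its Bessel case, and show in particular that relevance is necessary for co-tempered parameters but not in general. For the other members of Arthur packets, \cite{GGP2} leaves open even the formulation of a precise conjecture. The study of the $m_i$ was proposed in \cite{PrExt}. To our knowledge, a branching law for all irreducible representations in arbitrary rank has been available only for general linear groups, by work of Chan \cite{Chan}; see also \cite{Pat}.

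We now describe the answer. Let $\phi,\phi'$ be the $L$-parameters of $\pi,\pi'$. With the normalization of Section \ref{conventions}, they are representations of $W_E\times\mathrm{SL}_2(\C)$ which are conjugate self-dual of opposite signs. Write $\nu$ for the absolute value of $E$ and $\rho^*$ for the conjugate dual of $\rho$. Restrict the parameters along $w\mapsto(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$, and write the resulting \emph{infinitesimal parameters} as
\[
\bigoplus_\rho\rho\otimes U_\rho,\qquad \bigoplus_\rho\rho\otimes U'_\rho,
\]
with $\rho$ running over the irreducible representations of $W_E$. The spaces $U=\bigoplus U_\rho$ and $U'=\bigoplus U'_\rho$ carry bilinear forms which pair degree $\rho$ with degree $\rho^*$. On each set of degrees $\nu^{\mathbb R}\rho\cup\nu^{\mathbb R}\rho^*$, one form is symmetric and the other is alternating.

Let $\sH$ be the product of the groups of graded isometries of $U$ and $U'$. Let $\X$ be the space of pairs $x=(N,N')$ of skew-adjoint operators on $U,U'$ which multiply the degree by $\nu$. The finitely many $\sH$-orbits in $\X$ are the pairs of $L$-parameters with the given infinitesimal parameters. Put
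\[
V=\bigoplus_\rho\Hom(U_{\nu^{1/2}\rho},U'_\rho),\qquad Q_x(v)=\mathrm{tr}\bigl((N'v-vN)v^*\bigr),
\]
where $v^*$ is the adjoint of $v$. Then $Q_x$ is a quadratic form on $V$ with radical $\{v:N'v=vN\}$. We have $Q_x(v)=\langle x,\mu(v)\rangle$ for the moment map $\mu(v)=(-v^*v,vv^*)\in\X^*$.

\begin{definition}
Let $\cL=p_!\,\C_{\{\re Q_x(v)\le0\}}$, where $p:\X\times V\to\X$ is the projection.
\end{definition}

This $\sH$-equivariant complex is the topological form of a Gauss sum. The real part of a non-degenerate form of rank $r$ has signature $(r,r)$. Hence the stalk $\cL_x$ is one dimensional and lies in degree $\dim V+\dim\rad Q_x$. The stabilizer of $x$ acts on it by
\[
\chi_x(g)=\det\bigl(g\mid V/\rad Q_x\bigr).
\]
In Section \ref{completionA} we give $\cL$ a mixed Hodge structure for which its stalks are pure of weight $0$.

Let $C$ be the orbit of $x$, and let $T$ be a small ball around $x$ in an affine slice transversal to $C$. The \emph{complex link} $Y_C\subset T$ is the section of $T$ by a generic hyperplane which passes very near $x$ but not through it. It is empty if $C$ is open. Restriction gives a map
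\begin{equation}\label{link}
H^*(\cL_x)=H^*(T,\cL)\longrightarrow H^*(Y_C,\cL).
\end{equation}

For irreducible $\pi$, we write $\pi_t$ and $\pi_c$ for the representations of smaller classical groups in its Langlands data and in its cuspidal support. Our main result is the following.

\begin{theorem}\label{main}
Let $\pi,\pi'$ be any irreducible smooth representations of $G,G'$, and let $C\subset\X$ be the orbit of their $L$-parameters.
\begin{enumerate}
\item[(A)] If $m(\pi_c,\pi'_c)=0$, then $m_i(\pi,\pi')=0$ for all $i$. Otherwise
\[
m_i(\pi,\pi')=\sum_j\bigl[\,\mathrm{gr}^W_{j-i}\,\pH^j(\cL):\IC(\pi,\pi')\,\bigr],
\]
where $\IC(\pi,\pi')$ is the simple perverse sheaf on $\overline C$ attached to $\pi\boxtimes\pi'$ in Section \ref{partA}.
\item[(B)] One has $m(\pi,\pi')=1$ if and only if $m(\pi_t,\pi'_t)=1$ and the map \eqref{link} is zero.
\item[(C)] Assume that $m(\pi_t,\pi'_t)=1$.
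\begin{enumerate}
\item[(i)] If the part of $\{(x,v):N'v=vN\}$ lying over $C$ has an interior point in this variety, then $m(\pi,\pi')=1$. This holds if $\phi,\phi'$ come from a relevant pair of Arthur parameters.
\item[(ii)] If $m(\pi,\pi')=1$, then
\[
\frac{L(s+\frac12,\phi^\vee\otimes\phi')}{L(s+1,\phi,\mathrm{Ad})\,L(s+1,\phi',\mathrm{Ad})}
\]
has no zero at $s=0$. Moreover the monodromy operators of the Aubert duals of $\pi,\pi'$, viewed as lowering operators, form a point of $\mu(V)$.
\item[(iii)] Suppose that $\phi,\phi'$ are trivial on $\mathrm{SL}_2(\C)$, as for unramified representations. Then $m(\pi,\pi')=1$ if and only if
\[
\dim U'_\rho\ \ge\ \min\bigl(\dim U_{\nu^{1/2}\rho},\ \dim U_{\nu^{-1/2}\rho}\bigr)-\epsilon'_\rho\qquad\text{for all }\rho,
\]
and the same holds with $U,U'$ exchanged. Here $\epsilon'_\rho=1$ if $\rho=\rho^*$ and the form on $U'_\rho$ is of alternating type, and $\epsilon'_\rho=0$ otherwise.
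\end{enumerate}
\end{enumerate}
\end{theorem}

The first condition in (B) is decided by Theorem \ref{tempered}. The second depends only on $(U,U',N,N')$, so it is the same for metaplectic groups as for linear ones. The last sentence of (C)(i) is the existence assertion in the conjecture of \cite{GGP2}; we claim no novelty for its Bessel case, for which see \cite{CCW}.

The proof runs as follows. In Section \ref{unique} we show that a family of modules over graded Hecke algebras which satisfies the open--closed exact sequences is unique, and we write it down. For Part (A) we check that both $\cC$ and $\cL$ give such a family. Part (B) follows by localizing at $C$. Part (C) uses vanishing cycles and the Fourier transform. The use of Hecke modules in branching problems goes back to Chan and Savin \cite{CS}. That a period should correspond to a quantization of the symplectic representation $\phi^\vee\otimes\phi'$ is a principle of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}.

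\section{A uniqueness theorem for Hecke modules}\label{unique}

\subsection{The algebras}
We identify irreducible representations of $W_E$ with supercuspidal representations of the groups $\GL_d(E)$, and call them \emph{letters}. Suppose that for each letter $\rho=\rho^*$ we are given $r(\rho),r'(\rho)\in\frac12\Z_{\ge0}$, exactly one of which is an integer. Put
\[
(c(\rho),c'(\rho))=\begin{cases}(r(\rho),-r'(\rho))&\text{if }r(\rho)>r'(\rho),\\(-r(\rho),r'(\rho))&\text{if }r(\rho)<r'(\rho).\end{cases}
\]

A \emph{word} is a sequence of letters $\mathbf w=(\rho_1,\dots,\rho_n;\rho'_1,\dots,\rho'_{n'})$. Let $S=\C[[z_1,\dots,z_n,z'_1,\dots,z'_{n'}]]$. The Weyl group $\cW$ of type $B_n\times B_{n'}$ acts on words and on $S$, a sign change acting by $\rho_a\mapsto\rho_a^*$ and $z_a\mapsto-z_a$. The simple roots of the first factor are $z_a-z_{a+1}$ and $z_n$. We call $\mathbf w$ \emph{marked} for $z_a-z_{a+1}$ if $\rho_a=\nu\rho_{a+1}$, and marked for $z_n$ if $\rho_n=\nu^{c(\rho)}\rho$ for some $\rho=\rho^*$. For the second factor we use $c'$.

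For an orbit $\beta$ of words, put $\Pol_\beta=\bigoplus_{\mathbf w\in\beta}S$, with projectors $e_{\mathbf w}$. For a simple reflection $s$ with root $\alpha$, define an operator $\tau_s$ from the summand $\mathbf w$ to the summand $s\mathbf w$ by the table
\[
\begin{array}{c|cc}
&\mathbf w\text{ marked}&\mathbf w\text{ not marked}\\\hline
s\mathbf w\ne\mathbf w&\alpha s&s\\
s\mathbf w=\mathbf w&s&\alpha^{-1}(s-1)
\end{array}
\]
Let $A_\beta$ be the algebra generated by the $e_{\mathbf w}$, the $\tau_s$ and multiplication by $S$, and put $A=\bigoplus_\beta A_\beta$. Up to Morita equivalence, $A_\beta$ is the completion at a central character of a tensor product of graded Hecke algebras of types $A$ and $B$, the latter with parameters $r(\rho)$ or $r'(\rho)$. Indeed, such an algebra with parameters $k_\alpha$ is generated in its polynomial representation by the polynomials and the operators $\frac{\alpha+k_\alpha}{\alpha}(s-1)$, and cutting these by the $e_{\mathbf w}$ gives the table. This presentation is that of \cite{VV}.

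We use the following standard facts \cite{Lu89}. The centre $Z_\beta=\Pol_\beta^{\cW}$ is a power series ring. If $K$ is its fraction field, then $A_\beta\otimes K=\End_K(\Pol_\beta\otimes K)$. The products $\tau_w$ along chosen reduced expressions form a basis of $A_\beta$ over $\Pol_\beta$.

If $r(\rho)=0$, conjugation by $\prod_{\rho_a=\rho}z_a$ is an automorphism of $A$. It changes the sign of $\tau_se_{\mathbf w}$ when $s$ is the last reflection and $\rho_n=\rho$, and fixes the other generators. The same applies if $r'(\rho)=0$. We call these automorphisms and their products \emph{sign twists}.

Let $e_\rho$ be the sum of the $e_{\mathbf w}$ with $\rho_1=\rho$, and $e'_\rho$ the sum of those with $\rho'_1=\rho$. Prefixing a letter gives embeddings
\begin{equation}\label{embed}
A[[z]]\longrightarrow e_\rho Ae_\rho,\qquad A[[z]]\longrightarrow e'_\rho Ae'_\rho,
\end{equation}
which send $z$ to $z_1$ and to $z'_1$ respectively. Power series are always formed separately for each $\beta$.

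\subsection{Mackey systems}
\begin{definition}
A \emph{Mackey system} is a left $A$-module $P=\bigoplus P(\mathbf w)$, where $P(\mathbf w)=e_{\mathbf w}P$, with $P(\emptyset)=\C$ and with exact sequences of $A[[z]]$-modules
\begin{align}
0\to P[[z]]\to e_\rho P\to Ae'_{\nu^{1/2}\rho}\otimes_{A[[z]]}P[[z]]\to0,\label{M1}\\
0\to P[[z]]\to e'_\rho P\to Ae_{\nu^{1/2}\rho}\otimes_{A[[z]]}P[[z]]\to0\label{M2}
\end{align}
for every letter $\rho$. On the third terms, $A$ acts by left multiplication and $z$ acts through $P[[z]]$.
\end{definition}

By the basis theorem, the $\mathbf w$-component of the third term of \eqref{M1} has a filtration by $S$-modules with the following quotients, where $\mathbf w_b$ is $\mathbf w$ with $\rho_1$ and $\rho'_b$ deleted:
\begin{equation}\label{pieces}
\begin{aligned}
&P(\mathbf w_b)[[z_1,z'_b]]/(z_1-z'_b)&&\text{for each $b$ with }\rho'_b=\nu^{1/2}\rho_1,\\
&P(\mathbf w_b)[[z_1,z'_b]]/(z_1+z'_b)&&\text{for each $b$ with }\rho'^*_b=\nu^{1/2}\rho_1.
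\end{aligned}
\end{equation}
The same holds for \eqref{M2} with the two sides exchanged.

A \emph{shuffle} of $\mathbf w$ is a total order $\prec$ on its $n+n'$ places which extends the orders on the two sides. Write $\rho_a,z_a$ for the letter and the variable at a place $a$ on either side, and put
\[
F_{\mathbf w,\prec}=\prod_{\substack{a\prec b\\ \rho_b=\nu^{1/2}\rho_a}}(z_a-z_b)\prod_{\substack{a\prec b\\ \rho_b^*=\nu^{1/2}\rho_a}}(z_a+z_b)\ \in\ e_{\mathbf w}\Pol_\beta .
\]
In both products, $a$ and $b$ are required to lie on opposite sides.

\begin{theorem}\label{uniqueness}
Let $P$ be a Mackey system. Then $|r(\rho)-r'(\rho)|=\frac12$ for all $\rho=\rho^*$. After a sign twist which is independent of $\beta$, the module $P_\beta$ is isomorphic to the submodule of $\Pol_\beta$ generated by the $F_{\mathbf w,\prec}$.
\end{theorem}

We first prove two lemmas. Note that $\alpha s$ lies in $A_\beta$ for every simple root $\alpha$, and that $(\alpha s)^2=-\alpha^2$. Therefore, for a prime $\mathfrak p$ of $S$,
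\begin{equation}\label{move}
s:P(\mathbf w)_{\mathfrak p}\xrightarrow{\ \sim\ }P(s\mathbf w)_{s\mathfrak p}\qquad\text{if }\alpha\notin\mathfrak p.
\end{equation}

\begin{lemma}\label{torsion}
Each $P(\mathbf w)$ is a finitely generated torsion-free $S$-module of rank one.
\end{lemma}

\begin{proof}
We use induction on the length of $\mathbf w$. Finite generation and the rank follow from \eqref{pieces}. If one side of $\mathbf w$ is empty, the third terms vanish and $P(\mathbf w)$ is free.

Suppose that both sides are non-empty. By \eqref{M1}, a non-zero associated prime of $P(\mathbf w)$ has the form $(z_1\pm z'_b)$. By \eqref{M2}, it has the form $(z'_1\pm z_a)$. So it is $(z_1\pm z'_1)$. The prime $(z_1-z'_1)$ would require both $\rho'_1=\nu^{1/2}\rho_1$ and $\rho_1=\nu^{1/2}\rho'_1$, so it occurs for no word of this length. By \eqref{move}, applied along a reduced expression of the sign change of $z'_1$, neither does $(z_1+z'_1)$.
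\end{proof}

Suppose that $\mathbf w\neq s\mathbf w$ and that one of these words is marked for $\alpha$. The composite of the two maps $\tau_s$ between $P(\mathbf w)$ and $P(s\mathbf w)$ is $\pm\alpha$. So exactly one of the two maps is onto after localization at $(\alpha)$.

\begin{lemma}\label{direction}
The map which is onto at $(\alpha)$ goes from the unmarked word to the marked one. Moreover $|r(\rho)-r'(\rho)|=\frac12$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $s$ belongs to the first factor. By \eqref{move}, we may assume that the one or two letters involved in $s$ come last on their side. The first arrows of \eqref{M1} and \eqref{M2} are isomorphisms at $(\alpha)$, so we may delete all the other letters. Let $\mathbf u$ be the one of the two words for which $\tau_s:P(s\mathbf u)\to P(\mathbf u)$ is onto. We must
\begin{enumerate}
\item[(a)] exclude the case $\mathbf u=(\rho,\nu\rho)$, and
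\item[(b)] prove that $y=c(\rho)$ when $\mathbf u=(\nu^y\rho)$, with $\rho=\rho^*$ and $|y|=r(\rho)\ne0$.
\end{enumerate}
In either case let $\theta$ be the first letter of $\mathbf u$, and put $\kappa=\nu^{-1/2}\theta$. For a letter $\gamma$, let $R(\gamma)$ be the cokernel of $\tau_s:P(s\mathbf u;\gamma)\to P(\mathbf u;\gamma)$. Since $\tau_s$ is onto on the first terms of \eqref{M2}, this is also its cokernel on the third terms.

Take $\gamma=\kappa$ and localize at $\mathfrak p=(\alpha,z_1-z'_1)$. For each of the two words, exactly one quotient in \eqref{pieces} survives. The third terms are thus free of rank one over the discrete valuation ring $S_{\mathfrak p}/(z_1-z'_1)$, respectively its transform by $s$, with generators $1\otimes1$ and $\tau_s\otimes1$. As $\tau_s^2=\pm\alpha$, the module $R(\kappa)_{\mathfrak p}$ has length one.

Now take $\gamma=\kappa^*$ and localize at $\mathfrak p^*=(\alpha,z_1+z'_1)$. We have $\nu^{1/2}\kappa^*=\nu\theta^*$. In case (a), a surviving quotient would need the letter $\nu^{-1}\rho$ in $\mathbf u$. In case (b), it would need $1-y=\pm y$. Hence $R(\kappa^*)_{\mathfrak p^*}=0$, except possibly in case (b) with $y=\frac12$.

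Let $\tau'$ be the generator attached to the root $z'_1$. It commutes with $\tau_s$. In case (a) we have $z'_1\notin\mathfrak p$, so \eqref{move} gives $R(\kappa)_{\mathfrak p}\cong R(\kappa^*)_{\mathfrak p^*}$, a contradiction.

In case (b), suppose that $|y-\frac12|\ne r'(\rho)$. If $y\ne\frac12$, then $\tau'$ is invertible and we reach the same contradiction. If $y=\frac12$, then $\tau'$ acts on the one dimensional space $R(\kappa)$ with $\tau'z'_1+z'_1\tau'=-2$. This is impossible, because $z'_1$ acts by zero. Therefore $r'(\rho)=|y-\frac12|$. It follows that $|r(\rho)-r'(\rho)|=\frac12$, and that $y>0$ exactly when $r(\rho)>r'(\rho)$. So $y=c(\rho)$. As $r(\rho)$ and $r'(\rho)$ are not both zero, the last assertion holds for every $\rho=\rho^*$.
\end{proof}

\subsection{Proof of Theorem \ref{uniqueness}}
If $r(\rho)=0$, the reflection $s$ acts by a sign on $P(\rho)/z_1P(\rho)=\C$, and similarly if $r'(\rho)=0$. We choose the sign twist which makes all these signs $+1$.

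By Lemma \ref{torsion} we can embed $P_\beta$ in $\Pol_\beta\otimes K$. Its reflexive hull over $Z_\beta$ is an $A_\beta$-module of the form $\bigoplus f_{\mathbf w}S$. By \eqref{move} and Lemma \ref{direction},
\[
\mathrm{div}f_{s\mathbf w}=s(\mathrm{div}f_{\mathbf w})\qquad\text{for all }s,\mathbf w.
\]

We claim that $f_{\mathbf w}$ has even order along $\alpha$ when $s\mathbf w=\mathbf w$. The reflection $s$ acts on $f_{\mathbf w}S/\alpha f_{\mathbf w}S$ by $(-1)^{\mathrm{ord}_\alpha f_{\mathbf w}}$. If $\mathbf w$ is not marked, this sign is $+1$ because $\alpha^{-1}(s-1)$ preserves $f_{\mathbf w}S$. If $\mathbf w$ is marked, delete the other letters as in Lemma \ref{direction}; the sign is $+1$ by our choice of twist. By conjugation, the order is even along every root hyperplane of the stabilizer of $\mathbf w$. This stabilizer is a reflection group, so our divisors are the pull-back of a divisor of $Z_\beta$. Since $Z_\beta$ is factorial, we may rescale the embedding so that the hull of $P_\beta$ is $\Pol_\beta$.

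Given a shuffle, start with $1\in P(\emptyset)$ and apply the first arrows of \eqref{M1} and \eqref{M2}, adding the letters from last to first. We obtain an element $p_{\mathbf w,\prec}\in P(\mathbf w)$. Its order at a prime of height one is the length of $P(\mathbf w)/Sp_{\mathbf w,\prec}$ at that prime. By \eqref{pieces} and Lemma \ref{torsion}, $p_{\mathbf w,\prec}$ is a unit times $F_{\mathbf w,\prec}$.

It remains to show that these elements generate $P_\beta$. By induction, it is enough to show that the images of the first arrows generate $P_\beta$ when the words of $\beta$ are not empty. If not, $P_\beta$ has a simple quotient $L$ in which all these images vanish. Among the letters $\rho$ with $e_\rho L\ne0$ or $e'_\rho L\ne0$, take one with the largest real exponent. Say $e_\rho L\ne0$. Then $e_\rho L$ is a quotient of the third term of \eqref{M1}. This forces $e'_{\nu^{1/2}\rho}L\ne0$, contrary to the choice of $\rho$. \qed

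\section{Part A of Theorem \ref{main}}\label{partA}

\subsection{Conventions}\label{conventions}
We let $W$ and $W'$ vary in their Witt towers, and write $\tau\rtimes\pi$ for normalized parabolic induction. We make two adjustments.
\begin{enumerate}
\item In the Fourier--Jacobi case, $\GL_k(E)$ acts in the mixed model of $\omega$ through a unitary character, which is genuine in the symplectic case. On the first tower we include the twist by this character in the symbol $\rtimes$. In the skew-hermitian case we twist $\phi$ by its inverse.
\item If $E\neq F$, then on the second tower we replace $\tau$ and $\phi'$ by their Galois conjugates.
\end{enumerate}

We use the local Langlands correspondence of \cite{Ar,Mok,KMSW,Moe}, and that of \cite{GS} for the metaplectic group, relative to $\omega$. It is compatible with the Langlands classification, and tempered representations have bounded parameters. We need two more of its properties, which come from its compatibility with Plancherel measures. First, infinitesimal parameters are compatible with parabolic induction. Secondly, let $\pi_c$ be supercuspidal, let $\rho=\rho^*$, and let $r(\rho)\ge0$ be the point at which $\nu^s\rho\rtimes\pi_c$ reduces. Then the parameter of $\pi_c$ is
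\begin{equation}\label{cusp}
\bigoplus_{\rho=\rho^*}\rho\boxtimes\bigl(S_{2r(\rho)-1}\oplus S_{2r(\rho)-3}\oplus\cdots\bigr),
\end{equation}
where $S_a$ is irreducible of dimension $a$, and is zero for $a\le0$. Here $r(\rho)$ is an integer if $\rho$ has the sign of the parameter, and lies in $\frac12+\Z$ otherwise.

From now on we fix $\pi_c$ and $\pi'_c$. This fixes $r$, $r'$ and the algebra $A$.

\subsection{Two realizations of the Hecke algebra}
For a word $\mathbf w$, consider the representation with coefficients in $S$
\[
I(\mathbf w)=(\nu^{z_1}\rho_1\times\dots\times\nu^{z_n}\rho_n\rtimes\pi_c)\boxtimes(\nu^{z'_1}\rho'_1\times\dots\times\nu^{z'_{n'}}\rho'_{n'}\rtimes\pi'_c).
\]
Put $I_\beta=\bigoplus_{\mathbf w\in\beta}I(\mathbf w)$. It is a projective generator of a Bernstein block after extension of scalars to the completion of the centre at $\beta$. This extension is flat, so the higher derived functors of $\cC$ vanish on $I_\beta$.

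Each $\beta$ determines infinitesimal parameters, and hence $\X_\beta$, $\sH_\beta$ and $\cL_\beta$. By \eqref{cusp}, the open orbit of $\X_\emptyset$ carries cuspidal local systems. To describe them, let $g_a$ be the element of the stabilizer which is $-1$ on the summand $\rho\boxtimes S_a$ of one of the parameters and $1$ elsewhere, with $g_0=1$. A character $\eta$ is cuspidal if $\eta(g_{a+2})=-\eta(g_a)$ whenever $a\ge0$ and $\rho\boxtimes S_{a+2}$ occurs. Fix such a character, and let $\cS(\emptyset)$ be its intersection complex.

For a letter $\rho$, consider the variety of pairs $(x,\ell)$, where $\ell\subset U_{\rho^*}$ is an isotropic line with $N\ell=0$. Passing to $\ell^\perp/\ell$ gives a point of the smaller variety, up to conjugacy. Pull-back along this map, followed by the proper push-forward which forgets $\ell$, defines Lusztig's induction $\Ind_\rho$. Define $\Ind'_\rho$ in the same way with $U'$. Put
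\[
\cS(\mathbf w)=\Ind_{\rho_1}\cdots\Ind_{\rho_n}\Ind'_{\rho'_1}\cdots\Ind'_{\rho'_{n'}}\cS(\emptyset),\qquad\cS_\beta=\bigoplus_{\mathbf w\in\beta}\cS(\mathbf w).
\]
We write $\Ext_{\sH}$ for the product of the equivariant Ext groups in all degrees, and disregard shifts inside it.

\begin{theorem}\label{quoted}
The following statements are known.
\begin{enumerate}
\item There are isomorphisms
\[
\End(I_\beta)\cong A_\beta\cong\Ext_{\sH}(\cS_\beta,\cS_\beta).
\]
The $e_{\mathbf w}$ are the projectors onto the summands. The variables of $S$ are the deformation parameters on the left, and the Chern classes of the tautological lines on the right. The embeddings \eqref{embed} are given by induction on both sides.
\item The sheaf $\cS(\emptyset)$ is the clean extension of its local system. Every simple equivariant perverse sheaf on $\X_\beta$ has a cuspidal support, which is preserved by induction. There are no Ext groups between different supports. The simple sheaves with support $\cS(\emptyset)$ are the summands of $\cS_\beta$, up to shift. For each support, the Ext algebra has finite global dimension.
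\item The bijection $\pi\boxtimes\pi'\mapsto\IC(C,\eta)$ which results from (1) takes a representation to a sheaf on the orbit $C$ of its $L$-parameters. It takes $\pi_t\boxtimes\pi'_t$ to the sheaf with the same character $\eta$ on the orbit of the bounded parts of the parameters.
\end{enumerate}
\end{theorem}

The first isomorphism is Heiermann's description of the Bernstein blocks \cite{He11,He17,HW}, combined with Lusztig's reduction to graded Hecke algebras \cite{Lu89}; see also \cite{So22}. The second isomorphism and (2) are due to Lusztig \cite{LuCusp,Lu95}; see \cite{AMS18,So25} for disconnected groups. Statement (3) is the compatibility of both constructions with temperedness and with the Langlands classification \cite{LuCusp,AMS18,AMS22}. Recall here that a bounded parameter is determined by its infinitesimal parameter, its orbit being open.

All three statements remain true when one of the isomorphisms is composed with a sign twist. In the bijection, the simple left $A_\beta$-module attached to $\pi\boxtimes\pi'$ is the dual of $\Hom(I_\beta,\pi\boxtimes\pi')$.

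\subsection{Mackey theory for the groups}
Put $\varepsilon=1$ in the Bessel case and $\varepsilon=0$ in the Fourier--Jacobi case. Call an ordered pair of representations, one from each tower, \emph{basic} if the dimension of the first space exceeds that of the second by $\varepsilon$. Everything in this subsection is symmetric in the two towers.

Let $\Pi,\Pi'$ be smooth representations, and let $\tau$ be a smooth representation of $\GL_k(E)$ such that $(\tau\rtimes\Pi,\Pi')$ is basic. Let $\mathrm{Res}$ denote restriction to $G'$ in the Bessel case, and tensor product with $\bar\omega$ in the Fourier--Jacobi case. We recall the structure of $\mathrm{Res}(\tau\rtimes\Pi)$ from \cite[\S\S15--16]{GGP1} and \cite[\S1]{MW}.

In the Bessel case, $G'$ has an open orbit and at most one other orbit on the isotropic $k$-dimensional subspaces of $W$. In the Fourier--Jacobi case, $\bar\omega$ is realized in functions on $E^k$, which is the union of $\{0\}$ and its complement. The closed stratum gives the quotient $\nu^{1/2}\tau\rtimes\mathrm{Res}\,\Pi$. On the open stratum, $\tau$ enters through its restriction to the mirabolic subgroup. The Bernstein--Zelevinsky filtration \cite{BZ} of this restriction gives layers $j=1,\dots,k$, functorially in $\Pi$. For $j<k$, the $j$-th layer is parabolically induced, with an unramified twist of the derivative $\tau^{(j)}$ on the factor $\GL_{k-j}(E)$. The last layer is a submodule, compactly induced from the Bessel or Fourier--Jacobi subgroup. The coinvariants of its tensor product with $\Pi'$ are $\tau^{(k)}\otimes\cC(\Pi,\Pi')$.

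Suppose that $\Pi,\Pi'$ lie in finitely many Bernstein blocks. Call a character $\kappa$ of $E^\times$ \emph{auxiliary} if no unramified twist of $\kappa$ or $\kappa^*$ occurs in the cuspidal supports under discussion. We always take $\kappa$ of very large conductor.

\begin{lemma}\label{pad}
For $\kappa$ auxiliary, $\cC(\kappa\rtimes\Pi,\Pi')\cong\cC(\Pi,\Pi')$, functorially in $\Pi$ and $\Pi'$.
\end{lemma}

\begin{proof}
Let $\tau$ be a product of auxiliary characters, with $(\tau\rtimes\Pi,\Pi')$ basic. By Shapiro's lemma and the Bernstein decomposition, only the last layer has homology against $\Pi'$. Since $\dim\tau^{(k)}=1$, we get $\cC(\tau\rtimes\Pi,\Pi')\cong\cC(\Pi,\Pi')$. This proves the lemma whenever $(\kappa\rtimes\Pi,\Pi')$ can be made basic by adding auxiliary characters to its first member.

In the remaining case, add auxiliary characters to $\Pi'$ and use the case just proved. This reduces us to a basic pair $(\Pi,\Pi')$. In the Bessel case take a further auxiliary character $\kappa'$. Three applications of the case already proved give
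\[
\cC(\kappa\rtimes\Pi,\Pi')\cong\cC(\kappa\rtimes\Pi,\kappa'\rtimes\Pi')\cong\cC(\Pi,\kappa'\rtimes\Pi')\cong\cC(\Pi,\Pi').
\]

In the Fourier--Jacobi case, the Jacobi group is the stabilizer of an isotropic vector $e$. It has at most three orbits on isotropic lines. On the part of $\kappa\rtimes\Pi$ given by the line $Ee$, the centre of the Heisenberg group acts trivially, so this part contributes nothing. For the other lines in $e^\perp$, the twisted coinvariants under the Heisenberg group are parabolically induced, with $\GL_1(E)$ acting by $\kappa$ times a fixed character. They have no homology against $\Pi'$. Finally, the Heisenberg group acts simply transitively on the lines outside $e^\perp$, and this orbit gives $\cC(\Pi,\Pi')$.
\end{proof}

\begin{proposition}\label{repMackey}
The left $A$-module $P^{\rm rep}=\bigoplus_\beta\cC(I_\beta)$ has exact sequences \eqref{M1} and \eqref{M2}.
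\end{proposition}

\begin{proof}
Write $I_\beta=\Pi\boxtimes\Pi'$, and let $\rho$ be a letter of $\GL_k(E)$. By Lemma \ref{pad} we may assume that $(\rho\rtimes\Pi,\Pi')$ is basic. Take for $\tau$ the universal unramified twist of $\rho$, and make the flat extension of scalars to $Z_\beta[[z]]$. Only the top derivative of $\tau$ is non-zero, so we obtain an exact sequence
\[
H_1\to P^{\rm rep}_\beta[[z]]\to\cC(\nu^z\rho\rtimes\Pi,\Pi')\to\cC(\Pi,D\Pi')\to0.
\]
Here $H_1$ is the first homology of the closed stratum against $\Pi'$. The representation $D\Pi'$ is the space of $\GL_k(E)$-coinvariants of the tensor product of $\nu^{z+1/2}\rho$ with the Jacquet module of $\Pi'$.

By Shapiro's lemma and the geometric lemma for $\Pi'$, the module $H_1$ is killed by $\prod_b(z^2-z_b'^2)$. This monic polynomial is not a zero divisor on $P^{\rm rep}_\beta[[z]]$, as $P^{\rm rep}_\beta$ is finitely generated by induction. So the first arrow is zero.

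The functor $D$ takes the multiplicity space of the generalized $(\nu^{1/2}\rho)^*$-isotypic part of the Jacquet module. By the second adjointness theorem, it is right adjoint to induction from $\nu^{z+1/2}\rho$. On right $A$-modules it is therefore $M\mapsto Me'_{\nu^{1/2}\rho}$. The right exact functor $\cC$ is $M\mapsto M\otimes_AP^{\rm rep}$. Taking $M=A_\beta$ identifies $\cC(\Pi,D\Pi')$ with the third term of \eqref{M1}. The proof of \eqref{M2} is the same.
\end{proof}

Resolving $\pi\boxtimes\pi'$ by summands of sums of copies of $I_\beta$, we find
\begin{equation}\label{extA}
m_i(\pi,\pi')=\dim\Ext^i_A(P^{\rm rep},L),
\end{equation}
where $L$ is the simple module attached to $\pi\boxtimes\pi'$.

If $m(\pi_c,\pi'_c)=0$, then Proposition \ref{repMackey} and induction give $P^{\rm rep}=0$. This proves the first assertion of Part (A). We assume from now on that $m(\pi_c,\pi'_c)\ne0$. By Theorem \ref{tempered}, $P^{\rm rep}$ is then a Mackey system. In particular $|r(\rho)-r'(\rho)|=\frac12$.

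\subsection{Mackey theory for the sheaf}
Let $x$ lie in the open orbit of $\X_\emptyset$. Then $Q_x$ is non-degenerate, because the parameters are bounded. A summand $\rho\boxtimes S_a$ of one parameter and a summand $\rho\boxtimes S_b$ of the other contribute $\min(a,b)$ to $\dim V$. So
\[
\chi_x(g_a)=(-1)^{\sum_b\min(a,b)}.
\]
The difference $\min(a+2,b)-\min(a,b)$ is odd only for $b=a+1$. If $\rho\boxtimes S_{a+2}$ occurs in one parameter, then $\rho\boxtimes S_{a+1}$ occurs exactly once in the other, since $|r(\rho)-r'(\rho)|=\frac12$. Hence $\chi_x$ is cuspidal. We use this character to define $\cS(\emptyset)$.

\begin{proposition}\label{geomMackey}
The left $A$-module $P^{\rm geo}=\bigoplus_\beta\Ext_{\sH}(\cL_\beta,\cS_\beta)$ is a Mackey system.
\end{proposition}

\begin{proof}
The sheaf $\cS(\emptyset)$ is clean, and the stabilizer of a point in the open orbit of $\X_\emptyset$ is finite modulo its unipotent radical. Hence $P^{\rm geo}(\emptyset)=\C$.

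We shall use dimensional reduction in the following elementary form. Let $q$ be a vector bundle of rank $d$, with a function $f_0(y)+\langle g(y),u\rangle$ which is affine in the fibre variable $u$. A closed half-space has no cohomology with compact support, so
\begin{equation}\label{dimred}
q_!\,\C_{\{\re(f_0+\langle g,u\rangle)\le0\}}=\C_{\{g=0,\ \re f_0\le0\}}[-2d].
\end{equation}

We prove \eqref{M1}. Write $U=\ell\oplus U_1\oplus\ell^*$, with $\ell$ of degree $\rho^*$ and $\ell^*$ of degree $\rho$. The index $1$ will refer to the pair $(U_1,U')$. Let $\X^+=\{N\ell=0\}$, and let $q:\X^+\to\X_1$ be the projection. By adjunction,
\[
e_\rho P^{\rm geo}=\Ext_{\sH_1\times\mathbb G_m}\bigl(q_!(\cL|_{\X^+}),\cS_1\bigr).
\]

Fix dual basis vectors of $\ell$ and $\ell^*$. The fibre of $q$ has as coordinates the components $u\in(U_1)_{\nu\rho}$ and $u_0\in\ell$ of $N|_{\ell^*}$. The second is present only if $\rho^*=\nu\rho$ and the form of $U$ is alternating in these degrees. Write $v=(a,v_1,b)$, where
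\[
a=v|_\ell\in U'_{\nu^{-1/2}\rho^*},\qquad v_1\in V_1,\qquad b=v|_{\ell^*}\in U'_{\nu^{-1/2}\rho}.
\]
Up to signs which play no role,
\[
Q_x(v)=Q_{x_1}(v_1)+2\langle N'a,b\rangle+2\langle v_1u,a\rangle+u_0\langle a,a\rangle .
\]
Apply \eqref{dimred} to the variables $b,u,u_0$. We find that $q_!(\cL|_{\X^+})$ is, up to shift, the direct image with compact supports of $\C_{\{\re Q_{x_1}(v_1)\le0\}}$ from the variety
\[
\{(x_1,v_1,a):\ N'a=0,\quad v_1(U_1)\subset a^\perp,\quad\langle a,a\rangle=0\}.
\]
When $u_0$ is absent, the last equation holds automatically.

The closed part $a=0$ gives $\cL_1$. The group $\mathbb G_m$ acts trivially on it, so its Ext into $\cS_1$ is $P^{\rm geo}[[z]]$.

On the open part, $a$ spans an isotropic line $\ell'$ of degree $(\nu^{1/2}\rho)^*$ which is killed by $N'$. Let the index $2$ refer to the pair $(U_1,\ell'^\perp/\ell')$. The function $Q_{x_1}(v_1)$ depends only on the image of $(x_1,v_1)$ in $\X_2\times V_2$, and the fibres of $v_1\mapsto v_2$ are affine spaces. The group $\mathbb G_m$ scales $a$ freely, and on the quotient $z$ becomes the Chern class of $\ell'$. Thus the open part contributes
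\[
\Ext_{\sH_1}(\Ind'_{\nu^{1/2}\rho}\cL_2,\cS_1).
\]
For any equivariant complex $\cF$ on $\X_2$, composition gives a map
\[
Ae'_{\nu^{1/2}\rho}\otimes_{A[[z]]}\Ext_{\sH_2}(\cF,\cS_2)[[z]]\longrightarrow\Ext_{\sH_1}(\Ind'_{\nu^{1/2}\rho}\cF,\cS_1).
\]
Both sides are cohomological functors of $\cF$, since $Ae'_{\nu^{1/2}\rho}$ is projective over $A[[z]]$. By Theorem \ref{quoted}, the map is bijective on the summands of $\cS_2$, and both sides vanish on the other simple perverse sheaves. Hence it is always bijective, and the open part contributes the third term of \eqref{M1}.

It remains to see that the connecting map of the open--closed triangle is zero. By the basis theorem, the third term is killed by a monic polynomial in $z$. As in Proposition \ref{repMackey}, this polynomial is not a zero divisor on $P^{\rm geo}[[z]]$. This proves \eqref{M1}, and \eqref{M2} follows by symmetry.
\end{proof}

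Theorem \ref{uniqueness} now applies to both modules.

\begin{theorem}\label{comparison}
After sign twists of the isomorphisms in Theorem \ref{quoted}, we have
\[
P^{\rm rep}_\beta\ \cong\ \sum_{\mathbf w,\prec}A_\beta F_{\mathbf w,\prec}\ \cong\ P^{\rm geo}_\beta\qquad\text{for every }\beta.
\]
\end{theorem}

We make these twists, and denote by $\IC(\pi,\pi')$ the sheaf which then corresponds to $\pi\boxtimes\pi'$.

\subsection{Completion of the proof of Part A}\label{completionA}
We use equivariant complexes of mixed Hodge modules \cite{Sa,Ach}, with complex coefficients and with a square root of the Tate twist adjoined. We give each simple equivariant perverse sheaf $\cI$ weight $0$. Its stalks and costalks are pure of weight $0$, because the Slodowy slices carry contracting actions of $\mathbb G_m$.

Let $\mathcal K$ be the complex defined like $\cL$ on the space of all quadratic forms on $V$. Then $\cL$ is the pull-back of $\mathcal K$ under $x\mapsto Q_x$. The complex $\mathcal K$ is the Fourier--Sato transform of the direct image of $\C_V$ under the finite map $V\to\mathrm{Sym}^2V$. It is therefore a shift of a semisimple $\GL(V)$-equivariant perverse sheaf \cite[\S10.3]{KS}. We give it weight $0$. Its stalks are pure by the same contraction argument. This defines the Hodge structure on $\cL$, and the stalks of $\cL$ are pure of weight $0$.

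Filtering by orbits, and using the purity of the cohomology of classifying spaces, we see that $\cF=\cL$ has the property
\begin{equation}\label{pure}
\Ext^j_{\sH}(\cF,\cI)\text{ is pure of weight $j$, for all $j$ and all simple $\cI$.}
\end{equation}

The rest is a weight argument of a familiar kind; compare \cite{BGS,Kato}. Let $B$ be the graded Ext algebra of the direct sum of all the $\cI$. It is non-negatively graded, and $B_0$ is semisimple. Put $M(\cF)=\bigoplus_{\cI,j}\Ext^j_{\sH}(\cF,\cI)$. This is a finitely generated $B$-module.

Suppose that $\cF$ satisfies \eqref{pure}. Choose a complement $\bigoplus H^j_{\cI}$ to $B_{>0}M(\cF)$ which consists of Hodge substructures. The tautological morphism
\[
\cF\longrightarrow\cF_0=\bigoplus(H^j_{\cI})^*\otimes\cI[j]
\]
is a Hodge class, so it lifts to a morphism of mixed complexes. The complex $\cF_0$ is pure of weight $0$, and $M(\cF_0)\to M(\cF)$ is a projective cover. Its kernel is $M$ of the cone. So the cone again satisfies \eqref{pure}, and we can repeat the construction.

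Starting with $\cL$, we get pure complexes $\cF_0,\cF_1,\dots$ of weight $0$, such that $M(\cF_\bullet)$ is a minimal projective resolution of $M(\cL)$. The process stops, because $B$ has finite global dimension and a complex killed by $M$ is zero. Thus $\cL$ is an iterated extension of the $\cF_i[-i]$, and there is a spectral sequence
\[
E_1^{i,k}=\pH^k(\cF_i)\ \Longrightarrow\ \pH^{i+k}(\cL).
\]
By minimality, the maps $\cF_i\to\cF_{i+1}$ have entries in $B_{>0}$, so $d_1=0$. The higher differentials vanish because $E_1^{i,k}$ is pure of weight $k$. Hence
\begin{equation}\label{graded}
\mathrm{gr}^W_{j-i}\,\pH^j(\cL)\cong\pH^{j-i}(\cF_i).
\end{equation}
The number of shifted copies of $\IC(\pi,\pi')$ in $\cF_i$ is $\dim\Ext^i_A(P^{\rm geo},L)$. By Theorem \ref{comparison} and \eqref{extA}, it equals $m_i(\pi,\pi')$. This proves Part (A). \qed

\section{Part B of Theorem \ref{main}}

If $m(\pi_c,\pi'_c)=0$, then $m(\pi,\pi')$ and $m(\pi_t,\pi'_t)$ both vanish by Part (A). So assume that $m(\pi_c,\pi'_c)=1$, and write $\IC(\pi,\pi')=\IC(C,\eta)$. Let $\X^C$ be the union of the orbits whose closure contains $C$. It is open, and the inclusion $\iota:C\to\X^C$ is closed. Consider the restriction morphism
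\[
\mathrm{res}:\cL|_{\X^C}\longrightarrow\iota_*\iota^*\cL .
\]
Its target is pure of weight $0$. It is the simple perverse sheaf with character $\chi_x$, placed in perverse degree
\[
k(C)=\dim C+\dim V+\dim\rad Q_x .
\]

\begin{lemma}\label{criterion}
One has $m(\pi,\pi')=1$ if and only if $\eta=\chi_x$ and $\mathrm{res}$ is non-zero on $\pH^{k(C)}$. In that case there is a morphism $\cL\to\IC(C,\eta)[-k(C)]$ which is onto on perverse cohomology.
\end{lemma}

\begin{proof}
Suppose that $m(\pi,\pi')=1$. Then some shift of $\IC(C,\eta)$ is a summand of $\cF_0$. The morphism $\cL\to\cF_0$ is onto on perverse cohomology, because the spectral sequence degenerates. Project to the summand and restrict to $\X^C$. The target is now supported on $C$, so the morphism factors through $\mathrm{res}$. This gives the stated conditions, and shows that the shift is $-k(C)$.

Conversely, the conditions imply that $\IC(C,\eta)$ occurs in $\mathrm{gr}^W_{k(C)}\pH^{k(C)}(\cL)$. By Part (A), $m(\pi,\pi')\ne0$.
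\end{proof}

The orbit $C_t$ of $(\pi_t,\pi'_t)$ is open, so for it $\mathrm{res}$ is an isomorphism. By Lemma \ref{criterion} and Theorem \ref{quoted}(3), we have $m(\pi_t,\pi'_t)=1$ exactly when $\eta=\chi_{x_t}$ for $x_t\in C_t$.

We claim that $\chi_x=\chi_{x_t}$. Grade $U$ and $U'$ by the real exponents of the irreducible summands of $\phi$ and $\phi'$. This gives a grading of $V$, stable under the reductive centralizer of $x$, and $Q_x$ pairs opposite degrees. The non-zero degrees contribute trivially to the determinant. In degree zero, the maps between the summands of exponent $s\neq0$ are paired with those between the summands of exponent $-s$, so they also contribute trivially. What remains is the space $V$ of the bounded parts. This proves the claim. So the condition $\eta=\chi_x$ is the condition $m(\pi_t,\pi'_t)=1$.

Restriction of equivariant complexes to the slice $T$ is perverse exact up to a shift. It takes $\mathrm{res}$ to the morphism $\cL|_T\to\cL_x$, where the target is a skyscraper at $x$. For a holomorphic function $f$ on $T$ with $f(x)=0$, the vanishing cycle functor
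\[
\varphi_f(\cF)=\bigl(R\Gamma_{\{\re f\le0\}}\cF\bigr)\big|_{f=0}
\]
is perverse exact \cite[\S\S8.6, 10.3]{KS}, and it is the identity on skyscrapers at $x$.

Take for $f$ a generic linear form. Then $\cF\mapsto\varphi_f(\cF)_x$ is an exact functor from our perverse sheaves to vector spaces. A non-zero map to a simple perverse sheaf is onto. Hence $\mathrm{res}$ is non-zero on perverse cohomology if and only if the first arrow of the exact sequence
\[
H^*(\varphi_f(\cL|_T)_x)\longrightarrow H^*(\cL_x)\longrightarrow H^*(Y_C,\cL)
\]
is non-zero. The middle term is one dimensional, so this happens exactly when \eqref{link} is zero. This proves Part (B). \qed

\section{Part C of Theorem \ref{main}}

In this section $m(\pi_t,\pi'_t)=1$, so that $\eta=\chi_x$.

\subsection{A sufficient condition}
Take $x$ as the origin of $T$. Put $V_0=\rad Q_x$ and $h=\dim V_0$, and choose a complement $V_1$. For small $t\in T$, the form $Q_t$ is non-degenerate on $V_1$. Identify the orthogonal complement of $V_1$ with $V_0$ by projection, and let $q_t$ be the resulting form on $V_0$. Then $q_0=0$, and the radicals of $Q_t$ and $q_t$ correspond. Integrating along $V_1$ shows that $\cL|_T$ is a shift of the complex $\cL_q$ defined by the family $q_t$.

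Under the hypothesis of (i), we may take the interior point to be $(x,v)$ with $v\in V_0$. After shrinking $T$, the linear form $l_t=q_t(v,\cdot)$ is then non-zero for every $t\ne0$. Choose a hermitian metric on $V_0$, and let $u_t$ be the vector dual to $l_t$. For a small $\delta>0$, the continuous section $s(t)=v+\delta u_t$ satisfies
\[
q_t(s(t))=f(t)+2\delta|l_t|^2+O(\delta^2|l_t|^2),\qquad\text{where }f(t)=q_t(v).
\]
So $\re q_t(s(t))>\re f(t)$ for $t\ne0$. The closed set $\Sigma=\{t:\re q_t(s(t))\le0\}$ therefore contains $0$, and lies in $\{\re f<0\}\cup\{0\}$.

The Thom class of the graph of $s$ gives the first of the morphisms
\[
\C_\Sigma[-2h]\longrightarrow\cL_q\longrightarrow\C_{\{0\}}[-2h].
\]
Both are isomorphisms on the stalks at $0$. Apply $\varphi_f$, using the formula above, which makes sense for every complex of sheaves. The position of $\Sigma$ gives $\varphi_f(\C_\Sigma)=\C_{\{0\}}$. So the second morphism becomes a split surjection. Since $\varphi_f$ is perverse exact on complex constructible complexes, the second morphism is non-zero on perverse cohomology. By Lemma \ref{criterion}, $m(\pi,\pi')=1$.

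The map $\mu$ sends $V_0$ to the conormal space $T^*$ of $C$ at $x$, and
\[
q_t(v)=\langle t,\mu(v)\rangle+O(|t|^2).
\]
If $\mu:V_0\to T^*$ is a submersion at $v$, then $t\mapsto q_t(v',\cdot)$ has injective differential at $0$, uniformly for $v'$ near $v$. So
\begin{equation}\label{dominant}
\text{the hypothesis of (i) holds if $\mu:V_0\to T^*$ is dominant.}
\end{equation}

Now let $\phi,\phi'$ come from Arthur parameters, and let $\xi\in T^*$ be the lowering operator of the Arthur $\mathfrak{sl}_2$. By $\mathfrak{sl}_2$-theory, the orbit of $\xi$ under the stabilizer of $x$ is open in $T^*$. Relevance means that the two Arthur parameters are orthogonal sums of matching summands $M\boxtimes S_b$ and $M\boxtimes S_{b\pm1}$, where $S_0=0$. On each such pair, the odd lowering operator of $\mathfrak{osp}(1|2)$ acting on $S_b\oplus S_{b\pm1}$ is a square root of the even one. This gives $v\in V_0$ with $\mu(v)$ conjugate to $\xi$; it is Yun's correlator \cite[\S4]{GGP2}. So \eqref{dominant} applies, and (i) is proved.

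\subsection{Necessary conditions}
The complex $\cL$ is the Fourier--Sato transform of $\mu_!\C_V$. Since $\mu$ is affine, $\mu_!\C_V$ has perverse cohomology only in degrees $\ge\dim V$. So $\cL$ has perverse cohomology only in degrees $\ge\dim V+\dim\X$. If $m(\pi,\pi')=1$, Lemma \ref{criterion} gives $k(C)\ge\dim V+\dim\X$, that is,
\[
\dim\rad Q_x\ \ge\ \operatorname{codim}C .
\]
The left side is the order of the pole of $L(s,\phi^\vee\otimes\phi')$ at $s=\frac12$. The right side is the dimension of the kernel of $\mathrm{ad}\,x$ on $\X^*$, which is the order of the pole at $s=1$ of the product of the adjoint $L$-functions. This is the first assertion of (ii).

By \cite{EM}, the Fourier transform induces the Iwahori--Matsumoto involution on simple modules, and this corresponds to Aubert duality. So the transform of $\IC(C,\eta)$ is a simple perverse sheaf on the closure of the orbit $\hat C\subset\X^*$ of the Aubert duals. By Lemma \ref{criterion}, $\mu_!\C_V$ maps to a shift of this sheaf, and the map is onto on perverse cohomology. It remains non-zero on an open set in which $\hat C$ is closed. Hence $\mu_!\C_V$ has a non-zero stalk on $\hat C$, and $\hat C\subset\mu(V)$. This proves (ii).

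\subsection{Completion of the proof of Theorem \ref{main}}
In the situation of (iii), $C=\{0\}$ and $\hat C$ is open. By (ii) and \eqref{dominant}, we have $m(\pi,\pi')=1$ exactly when $\mu:V\to\X^*$ is dominant. Each of the two factors of $\X^*$ has an open orbit, and $V$ is irreducible. So $\mu$ is dominant exactly when $v\mapsto v^*v$ and $v\mapsto vv^*$ both are.

Let $v_\rho:U_{\nu^{1/2}\rho}\to U'_\rho$ be the components of $v$. The component of $v^*v$ from $U_{\nu^{1/2}\rho}$ to $U_{\nu^{-1/2}\rho}$ is $(v_{\rho^*})^*v_\rho$. Different pairs $\{\rho,\rho^*\}$ thus involve independent variables. If $\rho\ne\rho^*$, this component is an arbitrary linear map of rank at most $\dim U'_\rho$. If $\rho=\rho^*$, it is an arbitrary bilinear form of rank at most $\dim U'_\rho$, of the same symmetry as the form on $U'_\rho$. Alternating forms have even rank. So $v\mapsto v^*v$ is dominant exactly when the inequalities in (iii) hold. The same argument applies to $vv^*$. \qed

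\section{A remark on explicit computation}

We first compute the smallest non-tempered example of the problem in \cite{Pr92}. Let $K/F$ be a quadratic extension, let $W$ be a quadratic space of dimension $4$ with discriminant $K$, and let $\dim W'=3$. Up to centres and components, we are restricting from $\GL_2(K)$ to $\GL_2(F)$, or to $D^\times$ for the quaternion division algebra $D$. Take the infinitesimal parameters of the trivial representations. Then $\X=\C^2$, $V=\C^2$, and in suitable coordinates
\[
Q_{(N,N')}(v_1,v_2)=Nv_1v_2+N'v_2^2 .
\]
The involution $v\mapsto-v$ splits $\cL$ according to the parity of the rank of $Q_x$. The odd part is a simple sheaf on the line $N=0$, and accounts for the trivial quotient of the trivial representation restricted to $D^\times$. The even part lies in perverse degree $4$. Its constituents are supported on $\X$, on $\{0\}$ and on $\{N=0\}$, and have weights $4$, $4$ and $3$. They give, for $\GL_2(F)$,
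\[
m(\mathrm{St},\mathrm{St})=1,\qquad m(1,1)=1,\qquad m_1(1,\mathrm{St})=1.
\]

The sufficient condition in (C)(i) is not necessary. Take the parameter $2\nu\oplus1\oplus2\nu^{-1}$ of $\mathrm{Sp}_4$ and the parameter $S_2$ of the metaplectic cover of $\mathrm{SL}_2$. Then $T$ and $V_0$ are dual planes, and $q_t(v)=\langle t,v\rangle^2$. Every $v$ lies in the radical of $q_t$ for a whole line of values of $t$, so the hypothesis of (C)(i) fails. But the rank of $q_t$ is $0$ at the origin and $1$ elsewhere. By parity the map \eqref{link} is zero, and Part (B) gives multiplicity one for the pair selected by Theorem \ref{tempered}.

We have not reduced Part (B) to a closed combinatorial rule on multisegments. However, Theorem \ref{comparison} makes each case a finite computation. If $\mathfrak m$ is the maximal ideal of $Z_\beta$, then $P^{\rm rep}_\beta/\mathfrak mP^{\rm rep}_\beta$ is a finite dimensional module given by the explicit polynomials $F_{\mathbf w,\prec}$. Its simple quotients are exactly the pairs with cuspidal support $\beta$ and $m(\pi,\pi')=1$.

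\end{document}
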